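\documentclass{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\E}{\mathcal E}
\newcommand{\dimv}{\dim_{\mathrm{vis}}}
\newcommand{\less}{\lambda_{\mathrm{ess}}}

\begin{document}

\title[Escaping geodesics]{Escaping geodesics on negatively curved manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hausdorff dimension of the set of geodesic rays which eventually leave every compact subset of a negatively curved manifold. Fern\'andez and Meli\'an proved that this set has full dimension on every hyperbolic surface of infinite area. We prove the same for hyperbolic manifolds of infinite volume in all dimensions, and for pinched variable curvature with bounded first derivative. For hyperbolic manifolds we also compute the dimension of the slowly escaping rays from the bottom of the essential spectrum, whenever this lies below the spectrum of hyperbolic space.
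\end{abstract}

\maketitle

\section{Setting}

Let $M$ be a complete connected Riemannian manifold of dimension $d+1\geq2$ whose sectional curvatures are at most $-1$. Fix $p\in M$ and let $\rho(x)$ be the distance from $p$ to $x$. Each vector $v$ of the unit sphere $S_p\subset T_pM$ determines a geodesic ray $\gamma_v$. The set of escaping directions is
\[
\E=\Big\{v\in S_p:\lim_{t\to\infty}\rho(\gamma_v(t))=\infty\Big\}.
\]
By Poincar\'e recurrence, escaping vectors are null for every invariant probability measure of the geodesic flow. On many manifolds of infinite volume they are Lebesgue null as well, and one asks for their Hausdorff dimension.

The model result is due to Fern\'andez and Meli\'an \cite{FM}: on a hyperbolic surface of infinite area, $\E$ has dimension $1$. The difficult case is when Brownian motion is recurrent, for then $\E$ has measure zero. Meli\'an, Rodr\'{\i}guez and Tour\'{\i}s \cite{MRT} gave lower bounds, in a visual metric, for surfaces of variable pinched curvature. In higher dimensions there are results for particular classes of manifolds. G\"onye \cite{Go} obtained full dimension for tame geometrically infinite hyperbolic $3$-manifolds with injectivity radius bounded below. Kapovich and Liu \cite{KL} showed that the non-conical limit set of a finitely generated geometrically infinite Kleinian group has positive dimension. The closest work is that of Mj and Yang \cite{MY}. They proved that the non-conical limit set has maximal dimension for these Kleinian groups, for infinite regular covers of finite volume manifolds, and for hyperbolic surfaces of infinite area with zero Cheeger constant. To our knowledge it has remained open whether the theorem of Fern\'andez and Meli\'an holds for all hyperbolic manifolds of dimension at least three.

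The rays which do not escape are better understood. Their dimension is the critical exponent, by Bishop and Jones \cite{BJ}, and this is tied to the bottom of the spectrum by the Elstrodt--Patterson--Sullivan formula \cite{Su}. Riquelme and Velozo \cite{RV} showed that the rays which are recurrent but diverge on average have dimension equal to the entropy at infinity. This does not produce escaping rays: a cusped hyperbolic manifold of finite volume has positive entropy at infinity, and $\E$ is countable.

Our aim is to extend the theorem of Fern\'andez and Meli\'an to all dimensions and to variable curvature. The idea comes from multifractal analysis. For expanding interval maps with infinitely many branches, Fan, Jordan, Liao and Rams \cite{FJLR} showed that level sets which carry no invariant measure can still have a positive dimension $s_\infty$. They use a sequence of measures running off to infinity, with dimensions tending to $s_\infty$, and follow each of them for a very long time before passing to the next. The result is a w-measure in the sense of Gelfert and Rams \cite{GR}. We do the same for the geodesic flow; related concatenations appear in \cite{BJ,FM,MY}.

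What has to be found is a sequence of pieces of the dynamics which lie far from $p$ and have nearly maximal dimension. On surfaces one can use convex subsurfaces, but these have no counterpart in higher dimensions. We use instead the time reversal symmetry of the flow, together with a measurable version of the fact that a finite graph of average degree $D$ has a subgraph of minimal degree at least $D/2$.

Let $X$ be the universal cover of $M$ and $\Gamma$ the deck group. We also write $p$ for a fixed lift of $p$, and we regard functions on $M$ as $\Gamma$-invariant functions on $X$. The sphere $S_p$ is identified with the boundary $\partial X$. It carries the angular metric and the visual metric $e^{-(\xi|\zeta)_p}$, where $(\cdot|\cdot)_p$ is the Gromov product. The corresponding Hausdorff dimensions are written $\dim$ and $\dimv$. Always $\dim\leq\dimv$, with equality if $M$ is hyperbolic, that is, of constant curvature $-1$. Some statements use the condition
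\begin{equation}\tag{BG}
\text{the curvature tensor of $M$ and its covariant derivative are bounded.}
\end{equation}
It holds for hyperbolic manifolds, and it puts no restriction on the injectivity radius.

If $K\subset M$ is compact, possibly empty, and $U$ is a component of $M\setminus K$, let $\E(U)$ be the set of $v\in\E$ such that $\gamma_v(t)\in U$ for all large $t$.

\begin{thm}\label{main1}
If $U$ has infinite volume, then $\dimv\E(U)\geq d$. If in addition \textup{(BG)} holds, then
\[
\dim\E(U)=d.
\]
\end{thm}

This completes the following trichotomy. Its other assertions are classical, see \cite{Ni}.

\begin{cor}\label{tri}
For a complete hyperbolic manifold $M$ of dimension $d+1$, exactly one of the following holds.
\begin{enumerate}
\item $M$ has finite volume, and $\E$ is at most countable.
\item Brownian motion on $M$ is transient, and $\E$ has full measure.
\item $M$ has infinite volume, Brownian motion is recurrent, and $\E$ has measure zero and Hausdorff dimension $d$.
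\end{enumerate}
\end{cor}

For hyperbolic manifolds we can identify the exponent which plays the part of $s_\infty$. Let $\less$ be the bottom of the essential spectrum of the nonnegative Laplacian $\Delta$ on $L^2(M)$, and put
\[
s_\infty=\frac d2+\sqrt{\max\Big\{\frac{d^2}4-\less,\,0\Big\}}.
\]
By a \emph{rate} we mean a nondecreasing function $f:[0,\infty)\to[0,\infty)$ tending to infinity. For a rate $f$ let
\[
\E_f=\{v\in\E:\rho(\gamma_v(t))\leq f(t)\text{ for all large }t\}.
\]

\begin{thm}\label{main2}
Let $M$ be a noncompact complete hyperbolic manifold. For every $\alpha\geq0$,
\begin{equation}\label{speed}
\dim\Big\{v\in\E:\liminf_{t\to\infty}\frac{\rho(\gamma_v(t))}t\leq\alpha\Big\}\leq s_\infty+\frac{\alpha d}2 .
\end{equation}
If $\less<d^2/4$, then for every rate $f$ with $f(t)=o(t)$,
\[
\dim\E_f=s_\infty .
\]
\end{thm}

Section 2 contains the geometric estimates. In Section 3 we introduce the pieces of dynamics mentioned above, which we call cores, and build a w-measure from a sequence of them. Theorem \ref{main1} is proved in Section 4, and Theorem \ref{main2} in Sections 5 and 6. Section 7 gives examples and consequences for limit sets.

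The following notation is used throughout.
\begin{itemize}
\item $|xy|$, $[x,y]$, $B(x,r)$ : distance, geodesic segment and closed ball in $X$.
\item $S_x$, $\sigma_x$ : the unit tangent sphere at $x$ and its normalised Lebesgue measure.
\item $\pi$, $g^t$ : the footpoint map and the geodesic flow on $T^1M$.
\item $L=\int\sigma_x\,\mathrm d\!\vol(x)$ : the Liouville measure, invariant under $g^t$ and $v\mapsto-v$.
\item $\Sh_x(y,r)$ : the set of $v\in S_x$ whose ray meets $B(y,r)$.
\end{itemize}

\section{Chains and distortion}

We recall some standard properties of the CAT$(-1)$ space $X$, see \cite{Bo,BH}. The Gromov product $(x|y)_w=\frac12(|wx|+|wy|-|xy|)$ extends continuously to $x,y\in X\cup\partial X$. It is $1$-Lipschitz in $w$, and $(x|y)_w+(w|y)_x=|wx|$ for $w,x\in X$. There is an absolute constant $\delta\geq1$ such that each side of a geodesic triangle lies within $\delta$ of the other two, and
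\begin{gather}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta,\label{hyp}\\
(x|y)_w\leq\dist(w,[x,y])\leq(x|y)_w+\delta.\label{near}
\end{gather}
Comparison with the hyperbolic plane gives
\begin{equation}\label{angle}
\sin\big(\tfrac12\angle_w(x,y)\big)\leq e^{-(x|y)_w}.
\end{equation}

Fix $a\geq1$ and put $b=a+4\delta$. The value of $a$ will be chosen in Sections 4 and 6.

\begin{defn}
A \emph{chain} is a finite or infinite sequence $x_0,x_1,\ldots$ in $X$ such that $|x_ix_{i+1}|\geq5b$ and $(x_{i-1}|x_{i+1})_{x_i}\leq a+\delta$ for all relevant $i$.
\end{defn}

The next lemma is the usual local-to-global principle.

\begin{lem}\label{chain}
In a chain, $(x_h|x_j)_{x_i}\leq b-\delta$ whenever $h<i<j$. In particular
\begin{equation}\label{progress}
|x_0x_{i+1}|\geq|x_0x_i|+|x_ix_{i+1}|-2b .
\end{equation}
An infinite chain converges to a point of $\partial X$. Let $\gamma$ be the geodesic from $x_0$ to the last point or to the limit of the chain. There are times $0=t_0<t_1<\cdots$ with $t_i\geq i$ such that $\gamma(t_i)$ is within $b$ of $x_i$, and $\gamma([t_i,t_{i+1}])$ is within $b$ of $[x_i,x_{i+1}]$.
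\end{lem}

\begin{proof}
We first show that $(x_h|x_{i+1})_{x_i}\leq a+2\delta$, by induction on $i>h$. The case $i=h+1$ is part of the definition. If the claim holds for $i-1$, then
\[
(x_h|x_{i-1})_{x_i}=|x_{i-1}x_i|-(x_h|x_i)_{x_{i-1}}>4b,
\]
and \eqref{hyp} applied to $x_{i-1},x_h,x_{i+1}$ gives the claim for $i$. The same argument for the reversed chain shows that $(x_{i+1}|x_j)_{x_i}>4b$. Applying \eqref{hyp} to $x_h,x_j,x_{i+1}$ now gives $(x_h|x_j)_{x_i}\leq a+3\delta=b-\delta$, and \eqref{progress} follows.

Since $(x_i|x_j)_{x_0}\geq|x_0x_i|-b$ for $j>i$, an infinite chain converges. By \eqref{near} each $x_i$ is within $b$ of a point $\gamma(t_i)$, and $t_{i+1}-t_i\geq b$ by \eqref{progress}. The last assertion follows from convexity of the distance function.
\end{proof}

We use two kinds of \emph{cost} of a segment. For $s>0$ let $\Phi_s(x,y)=s|xy|$. Under (BG), let $H(v)$ be the trace of the second fundamental form of the unstable horosphere of $v$, and let $\Phi_H(x,y)$ be the integral of $H$ along $[x,y]$. It is known that under (BG) the function $H$ is positive, bounded and uniformly H\"older continuous on $T^1X$ \cite[Chapter 7]{PPS}. Consequently \cite[Lemma 3.2]{PPS}, for each $r$ there is $C_r$ such that
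\begin{equation}\label{dist}
|\Phi(x,y)-\Phi(x',y')|\leq C_r\qquad\text{if }|xx'|\leq r,\ |yy'|\leq r
\end{equation}
for $\Phi=\Phi_H$. The same is obvious for $\Phi=\Phi_s$.

\begin{lem}\label{shadow}
Let $r\geq1$ and $|xy|\geq r+2$. Then $\sigma_x(\Sh_x(y,r))\leq C_re^{-d|xy|}$. Under \textup{(BG)},
\[
C_r^{-1}e^{-\Phi_H(x,y)}\leq\sigma_x(\Sh_x(y,r))\leq C_re^{-\Phi_H(x,y)},
\]
and the measures $\sigma_x$, $x\in X$, regarded as measures on $\partial X$, are all equivalent.
\end{lem}

\begin{proof}
If $w\in B(y,r)$ then $(w|y)_x\geq|xy|-r$. So the first bound follows from \eqref{angle}.

Assume (BG), and write the volume in polar coordinates about $x$ as $j(x,\cdot)\,\mathrm d\sigma_x\,\mathrm dt$. Along a ray from $x$, let $P(t)$ and $Q(t)$ be the shape operators of the spheres about $x$ and of the unstable horospheres. They solve the same Riccati equation, so
\[
(P-Q)'=-P(P-Q)-(P-Q)Q .
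\]
For $t\geq1$ both are bounded and at least the identity. Hence $\|P(t)-Q(t)\|\leq Ce^{-2t}$. Now $\partial_t\log j=\operatorname{tr}P$, and $j$ lies between positive constants at $t=1$. Therefore
\begin{equation}\label{jac}
\log j(x,y)=\Phi_H(x,y)+O(1)\qquad\text{for }|xy|\geq1 .
\end{equation}
By \eqref{dist}, $j(x,\cdot)$ is comparable to $e^{\Phi_H(x,y)}$ on $B(y,r+1)$. Each ray in $\Sh_x(y,r)$ spends time at least $1$ in $B(y,r+1)$, and every ray spends time at most $2$ in $B(y,1)$. The volumes of these balls lie between positive constants depending on $r$. Computing them in polar coordinates gives the two-sided bound.

Finally, let $x,x'\in X$ and let $Z\subset\partial X$ be compact. Let $Y_t$ be the set of points at distance between $t$ and $t+1$ from $x$ on the rays from $x$ to $Z$. Then $\sigma_x(Z)=\int_{Y_t}j(x,\cdot)^{-1}\,\mathrm d\!\vol$. By \eqref{dist} and \eqref{jac}, $j(x,\cdot)$ and $j(x',\cdot)$ are comparable on $Y_t$, uniformly for large $t$. Seen from $x'$, the set $Y_t$ lies in a shell of width $2|xx'|+1$. By \eqref{angle}, its directions lie in any given neighbourhood of $Z$ once $t$ is large. Hence $\sigma_x(Z)\leq C\sigma_{x'}(Z)$, with $C$ independent of $Z$.
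\end{proof}

\section{Tools}

In this section $\Phi$ is one of the costs $\Phi_s$ or $\Phi_H$. Whenever $\Phi_H$ is used, (BG) is assumed.

\subsection{Cores}

A core is a bounded part of $M$, far from $p$, in which a chain can always be continued in many ways.

\begin{defn}\label{core}
Let $k\geq5b$ be an integer. A \emph{$k$-core} for $\Phi$ consists of a nonempty $\Gamma$-invariant set $W\subset X$ on which $\rho$ is bounded, a function $\psi:W\to(0,\infty)$ bounded away from $0$ and $\infty$, and a number $T'$, with the following property. For all $x\in W$ and $z\in X$ there is a finite set $C(x,z)\subset W$ such that
\begin{enumerate}
\item[(C1)] each $y\in C(x,z)$ satisfies $k\leq|xy|\leq T'$ and $(z|y)_x\leq a$, and $\rho\geq k$ on $[x,y]$;
\item[(C2)] distinct $y,y'\in C(x,z)$ satisfy $(y|y')_x\leq\min\{|xy|,|xy'|\}-4b$;
\item[(C3)] $\displaystyle\sum_{y\in C(x,z)}\psi(y)\,e^{-\Phi(x,y)+|xy|/k}\geq\psi(x)$.
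\end{enumerate}
\end{defn}

Note that $\rho\geq k$ on $W$, and that a $k'$-core is a $k$-core if $k'\geq k$. A finite union of $k$-cores is a $k$-core: at each point take the largest of the weights $\psi$ defined there.

Cores will be built with two lemmas. The first turns a statement about most points into a statement about all points of a smaller set. It is here that reversibility is used.

\begin{lem}\label{prune}
Let $G\subset T^1M$ be a Borel set, let $\iota:G\to G$ be a Borel involution, and put $e(v)=\pi(\iota v)$. Let $\bar m$ be a finite measure on $M$, and let $\nu_x$ be a Borel family of measures of mass at most $1$ on $G\cap S_x$. Suppose that $m=\int\nu_x\,\mathrm d\bar m(x)$ is $\iota$-invariant. If a Borel set $W_0\subset M$ satisfies
\[
m\{v:\pi(v)\in W_0,\ e(v)\in W_0\}>\tfrac12\bar m(W_0),
\]
then there is a nonempty Borel set $W\subset W_0$ such that
\[
\nu_x\{v:e(v)\in W\}\geq\tfrac14\qquad\text{for all }x\in W .
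\]
\end{lem}

\begin{proof}
Write $I(V)=m\{v:\pi(v)\in V,\ e(v)\in V\}$, and define
\[
W_{i+1}=\{x\in W_i:\nu_x\{v:e(v)\in W_i\}\geq\tfrac14\},\qquad W=\bigcap_iW_i .
\]
Since $\iota$ preserves $m$ and exchanges $\pi$ and $e$,
\[
I(W_i)-I(W_{i+1})\leq2m\{v:\pi(v)\in W_i\setminus W_{i+1},\ e(v)\in W_i\}\leq\tfrac12\bar m(W_i\setminus W_{i+1}).
\]
Summing over $i$ gives $I(W)\geq I(W_0)-\frac12\bar m(W_0)>0$, so $W$ is nonempty. For $x\in W$ we have $\nu_x\{e\in W\}=\lim_i\nu_x\{e\in W_i\}\geq\frac14$.
\end{proof}

The second lemma is a covering argument of Vitali type.

\begin{lem}\label{select}
Let $\Phi=\Phi_d$ or $\Phi=\Phi_H$. Let $x\in X$, let $G\subset S_x$ be Borel, and let $\ell:G\to[5b,\infty)$ be a Borel function with finitely many values. Put $y(v)=\gamma_v(\ell(v))$, and let $\psi$ be a bounded nonnegative Borel function on $X$. Suppose that $\ell$ or $\psi$ is constant. Then there is a finite set $C\subset y(G)$ satisfying \textup{(C2)} and
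\[
\sum_{y\in C}\psi(y)e^{-\Phi(x,y)}\geq c\int_G\psi(y(v))\,\mathrm d\sigma_x(v).
\]
The constant $c>0$ depends only on $b$, $d$ and, for $\Phi_H$, on $X$.
\end{lem}

\begin{proof}
We choose the points of $C$ one at a time. Call $v\in G$ available if $y(v)$ satisfies the inequality in (C2) with every point already chosen. Among the available vectors of least $\ell$, take one for which $\psi(y(v))$ is at least half the supremum, and add $y(v)$ to $C$. The chosen points lie in a bounded set and are at least $8b$ apart, so the process stops.

Given $v\in G$, let $y$ be the point whose choice made $v$ unavailable. Then $|xy|\leq\ell(v)$ and $\psi(y)\geq\frac12\psi(y(v))$. Moreover $(y|y(v))_x>|xy|-4b$, that is, $(x|y(v))_y<4b$. By \eqref{near}, $v\in\Sh_x(y,4b+\delta)$. Thus
\[
\int_G\psi(y(v))\,\mathrm d\sigma_x\leq2\sum_{y\in C}\psi(y)\,\sigma_x(\Sh_x(y,4b+\delta)),
\]
and Lemma \ref{shadow} finishes the proof.
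\end{proof}

\subsection{W-measures}

To concatenate cores we must pass from one to the next without coming back towards $p$.

\begin{lem}\label{bridge}
Suppose that there is a $k$-core $V_k$ for every $k\geq k_0$, where $k_0\geq5b$. Then there are $k$-cores $W_k$, each a finite union of the $V_i$, and numbers $D_k<\infty$ and $R_k\to\infty$, with the following property. For all $x\in W_k$ and $z\in X$ there is $y\in W_{k+1}$ such that
\[
k\leq|xy|\leq D_k,\qquad(z|y)_x\leq a+\delta,\qquad\rho\geq R_k\text{ on }[x,y].
\]
\end{lem}

\begin{proof}
Let $\mathcal D=\{x\in X:\rho(x)=|px|\}$ be the Dirichlet domain. It meets every $\Gamma$-orbit, and it contains $[p,x]$ whenever it contains $x$. If $x,x'\in\mathcal D$, every point $w\in[x,x']$ is within $\delta$ of $[p,x]\cup[p,x']\subset\mathcal D$. Hence
\begin{equation}\label{dir}
\rho(w)\geq|pw|-2\delta\geq(x|x')_p-2\delta .
\end{equation}

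Put $Y_k=\mathcal D\cap\bigcup_{i\geq k}V_i$, and let $\Xi=\bigcap_k\overline{Y_k}$, with closures taken in $X\cup\partial X$. This is a nonempty compact subset of $\partial X$. If $x_k\in Y_k$, every accumulation point of $(x_k)$ belongs to $\Xi$. It follows that
\[
r_k:=\inf_{x\in Y_k}\sup_{\xi\in\Xi}(x|\xi)_p\longrightarrow\infty .
\]
The open sets $\{\xi:(x|\xi)_p>k\}$, $x\in Y_k$, cover $\Xi$. Take a finite subcover, and let $W_k$ be a finite union of cores $V_i$, $i\geq k$, containing the corresponding points $x$.

If $x\in W_k\cap\mathcal D$, there are $\xi\in\Xi$ with $(x|\xi)_p>r_k-1$ and $x'\in W_{k+1}\cap\mathcal D$ with $(x'|\xi)_p>k$. Apply \eqref{hyp}, \eqref{dir} and $\Gamma$-invariance. We find that every point of $W_k$ is joined to a point of $W_{k+1}$ by a segment on which
\[
\rho\geq R_k':=\min\{r_k-1,k\}-3\delta,
\]
and whose length is at most $D_k':=\sup_{W_k}\rho+\sup_{W_{k+1}}\rho$.

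It remains to control the initial direction. Given $x\in W_k$ and $z$, use the core $W_k$ to form a chain with $x_0=x$, $x_1\in C(x,z)$ and $x_{i+1}\in C(x_i,x_{i-1})$. Stop at $N=\lceil D_k'\rceil+k$, so that $|xx_N|\geq D_k'+k$. Join $x_N$ to a point $y\in W_{k+1}$ as above. Then $|xy|$ is at least $k$ and is bounded in terms of $k$. Also
\[
(x_1|x_N)_x\geq k-b,\qquad(x_N|y)_x\geq|xx_N|-|x_Ny|\geq k .
\]
So $(x_1|y)_x\geq4b-\delta>a+\delta$. Since $(z|x_1)_x\leq a$, inequality \eqref{hyp} forces $(z|y)_x\leq a+\delta$. Finally, $[x,y]$ is within $\delta$ of $[x,x_N]\cup[x_N,y]$. By Lemma \ref{chain} we may take $R_k=\min\{k-b,R_k'\}-\delta$.
\end{proof}

The following theorem is our version of \cite[Theorem 3.4]{FJLR}.

\begin{thm}\label{w}
Let $U$ be a component of the complement of a compact set. Suppose that for every large $k$ there is a $k$-core for $\Phi$ lying over $U$, with $a$ independent of $k$. Let $f$ be a rate.
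\begin{enumerate}
\item If $\Phi=\Phi_s$, then $\dimv(\E_f\cap\E(U))\geq s$.
\item If $\Phi=\Phi_H$, then $\dim(\E_f\cap\E(U))=d$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{The tree.} Take $W_k$, $k\geq k_0$, from Lemma \ref{bridge}, with weights $\psi_k$. We build a tree with vertices in $X$. The root $x_0=p$ has a single child $x_1\in W_{k_0}$. Then come the stages $k=k_0,k_0+1,\ldots$. Stage $k$ begins with $N_k$ generations in which a vertex $x$ with parent $z$ has as children the set $C(x,z)$ given by $W_k$. It ends with one generation in which $x$ has a single child, the point of $W_{k+1}$ given by Lemma \ref{bridge}. Every branch is a chain. Let $Z\subset\partial X$ be the set of limits of the branches.

Let $E_k$ be an upper bound for $\log(\sup\psi_k/\inf\psi_k)$, for the lengths and costs of all edges that can occur in stage $k$, and for $\rho$ on these edges. It can be chosen independently of the numbers $N_i$. We take $N_k$ so large that
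\begin{equation}\label{Nk}
N_k\geq k(E_{k_0}+\cdots+E_{k+1}),\qquad f(N_k)\geq E_{k+1}+b .
\end{equation}

On the edges of stage $k$ we have $\rho\geq\min\{k,R_k\}$. By Lemma \ref{chain}, the ray $\gamma$ from $p$ to a point of $Z$ escapes. It passes within $b$ of vertices lying over $U$ at which $\rho$ tends to infinity, so it is eventually in $U$. If $t\in[t_i,t_{i+1}]$ and the edge $[x_i,x_{i+1}]$ belongs to stage $k+1$, then $t\geq i\geq N_k$. Hence $\rho(\gamma(t))\leq E_{k+1}+b\leq f(t)$. Thus $Z\subset\E_f\cap\E(U)$.

\emph{The measure.} Give the root mass $1$, and divide the mass of each vertex among its children in proportion to the terms of (C3). A single child inherits all the mass. This defines a probability measure $\mu$ on the branches, which we push forward to $Z$. Write $\mu[x]$ for the mass of the vertex $x$.

Along a branch let $\ell_i=|x_ix_{i+1}|$ and $L_n=\sum_{i<n}\ell_i$, and let $k_i$ be the stage of the edge $[x_i,x_{i+1}]$. In (C3) the ratios of the weights telescope within each stage. So if $[x_{n-1},x_n]$ belongs to stage $k+1$, then
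\[
\log\mu[x_n]\leq\sum_{1\leq i<n}\Big(-\Phi(x_i,x_{i+1})+\frac{\ell_i}{k_i}\Big)+2(E_{k_0}+\cdots+E_{k+1}).
\]
By \eqref{Nk} the last term is at most $2n/k$, and similarly $\ell_n=o(n)$. Since $\ell_i\geq k_i\to\infty$, both $n$ and $\sum_{1\leq i<n}\ell_i/k_i$ are $o(L_n)$. By \eqref{progress}, $|px_n|=L_n+O(n)$. Each $x_i$ is within $b$ of $[p,x_{i+1}]$, so \eqref{dist} gives $\sum_{i<n}\Phi(x_i,x_{i+1})=\Phi(p,x_n)+O(n)$. We conclude that, uniformly over all branches,
\begin{equation}\label{mass}
\log\mu[x_n]\leq-\Phi(p,x_n)+o(|px_n|),\qquad\frac{|px_{n+1}|}{|px_n|}\longrightarrow1 .
\end{equation}

\emph{Separation.} For a vertex $y$ let
\[
O(y)=\{\zeta\in\partial X:(\zeta|y)_p\geq|py|-b\}.
\]
This set contains the limits of all branches through $y$, and it contains $\Sh_p(y,1)$. By \eqref{angle} its angular diameter is at most $Ce^{-|py|}$.

Let $y_1\neq y_1'$ be children of a vertex $x$, and put $h=\min\{|py_1|,|py_1'|\}$. Let $y$ and $y'$ be equal to, or descend from, $y_1$ and $y_1'$ respectively. We claim that
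\begin{equation}\label{sep}
(\zeta|\zeta')_p\leq h\qquad\text{for all }\zeta\in O(y),\ \zeta'\in O(y').
\end{equation}
By Lemma \ref{chain} and \eqref{hyp}, both $(\zeta|y_1)_p$ and $(\zeta'|y_1')_p$ are at least $h-b-\delta$. If \eqref{sep} failed, we would get $(y_1|y_1')_p\geq h-b-3\delta>h-2b$. But (C2) and \eqref{progress} give
\[
(y_1|y_1')_p\leq|px|+\min\{|xy_1|,|xy_1'|\}-4b\leq h-2b .
\]
This proves the claim. In particular, $O(y)$ and $O(y')$ are disjoint.

\emph{Proof of \textup{(1)}.} Let $\xi\in Z$ be the limit of the branch $(x_n)$, let $r$ be small, and choose $n$ with $|px_n|<\log(1/r)\leq|px_{n+1}|$. By \eqref{sep}, every point of $Z$ within visual distance $r$ of $\xi$ comes from a branch through $x_n$. By \eqref{mass}, the visual ball of radius $r$ about $\xi$ has measure at most $r^{s-o(1)}$. The mass distribution principle gives $\dimv Z\geq s$.

\emph{Proof of \textup{(2)}.} For small $r$, take on each branch the first vertex $y$ with $|py|\geq\log(1/r)$. The corresponding sets $O(y)$ are pairwise disjoint and have angular diameter at most $Cr$. By \eqref{mass} and Lemma \ref{shadow},
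\[
\mu[y]\leq r^{-o(1)}\sigma_p(O(y)).
\]
Sum this over those $y$ for which $O(y)$ meets a given cap of angular radius $r$. These sets lie in the concentric cap of radius $(C+1)r$, so the given cap has $\mu$-measure at most $r^{d-o(1)}$. Hence $\dim Z=d$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

The proof has two cases, according to whether or not a positive measure of vectors escapes inside $U$.

\begin{prop}\label{positive}
If the vectors in $T^1M$ whose rays escape and eventually stay in $U$ have positive Liouville measure, then the conclusions of Theorem \ref{main1} hold.
\end{prop}

\begin{proof}
Asymptotic rays stay a bounded distance apart. So $\E(U)$, as a subset of $\partial X$, does not depend on the base point. By Fubini's theorem $\sigma_x(\E(U))>0$ for some $x\in X$. By \eqref{angle}, $\E(U)$ has dimension at least $d$ in the visual metric based at $x$, and this metric is bi-Lipschitz to the one based at $p$. Under (BG), Lemma \ref{shadow} gives $\sigma_p(\E(U))>0$.
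\end{proof}

Now choose $a\geq1$ so large that a cap of angular radius $2\arcsin e^{-a}$ in the $d$-sphere has normalised measure at most $1/8$.

\begin{prop}\label{null}
Suppose that $U$ has infinite volume, and that the vectors whose rays escape and eventually stay in $U$ have zero Liouville measure. Let $\Phi=\Phi_d$, or let $\Phi=\Phi_H$ under \textup{(BG)}. Then for every large $k$ there is a $k$-core for $\Phi$ lying over $U$.
\end{prop}

\begin{proof}
Take $k\geq5b$ so large that the compact set $K$ defining $U$ lies in $\{\rho<k\}$. Let $c$ be the constant of Lemma \ref{select}, and choose $T\geq k$ with $ce^{T/k}\geq8$. Put $Q=\{x\in M:\rho(x)\leq k+T\}$. Since $U$ has infinite volume, there is a compact set $W_0\subset U\setminus Q$ with
\[
\vol W_0>4\vol Q .
\]
For $v\in\pi^{-1}W_0$ let $n(v)$ be the least $n\geq1$ such that $\pi(g^{nT}v)\in W_0\cup Q$.

We first show that $F=\{v\in\pi^{-1}W_0:n(v)=\infty\}$ is null. The sets $g^{nT}F$, $n\geq0$, are pairwise disjoint. So for every compact $Q'\subset M$,
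\[
\sum_{n\geq0}L\{v\in F:\pi(g^{nT}v)\in Q'\}\leq\vol Q'<\infty .
\]
By the Borel--Cantelli lemma almost every $v\in F$ escapes. Along its ray $\rho>k$, so the ray never meets $K$ and stays in $U$. By hypothesis $L(F)=0$.

The map $v\mapsto g^{n(v)T}v$ is injective and preserves $L$. Therefore the vectors which it sends into $\pi^{-1}Q$ have measure at most $\vol Q$. It follows that for large $N$ the set
\[
G=\{v\in\pi^{-1}W_0:n(v)\leq N,\ \pi(g^{n(v)T}v)\in W_0\}
\]
satisfies $L(G)>\frac12\vol W_0$. Reversing a segment shows that $\iota v=-g^{n(v)T}v$ is an involution of $G$, and it preserves $L$.

Apply Lemma \ref{prune} with $\bar m=\vol|_{W_0}$ and $\nu_x=\sigma_x|_{G}$, and lift the resulting set to $W\subset X$. For every $x\in W$, the vectors $v\in S_x$ lying over $G$ for which $y(v)=\gamma_v(n(v)T)$ belongs to $W$ have measure at least $1/4$. Each segment $[x,y(v)]$ has length between $T$ and $NT$, and $\rho\geq k$ on it.

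Let $z\in X$. By \eqref{angle} and the choice of $a$, the vectors with $(z|y(v))_x>a$ have measure at most $1/8$. Discard them, and apply Lemma \ref{select} with $\psi=1$ to those that remain. We obtain a finite set $C(x,z)\subset W$ satisfying (C1) and (C2), with
\[
\sum_{y\in C(x,z)}e^{-\Phi(x,y)+|xy|/k}\geq\frac c8\,e^{T/k}\geq1 .
\]
This is (C3).
\end{proof}

Theorem \ref{main1} follows from Propositions \ref{positive} and \ref{null} and Theorem \ref{w}. In the case of Proposition \ref{null} we have proved more: the dimension bounds hold for $\E_f\cap\E(U)$, however slowly the rate $f$ grows.

\section{Proof of Theorem \ref{main2}}

In this section and the next, $M$ is hyperbolic and noncompact. The spherical mean
\[
A_th(x)=\int_{S_x}h(\gamma_v(t))\,\mathrm d\sigma_x(v)
\]
is a self-adjoint contraction of $L^2(M)$. By Selberg's principle it is a function of the Laplacian, $A_t=\varphi_t(\Delta)$. Here $\varphi_t$ is the spherical function, given for $\lambda=s(d-s)\geq0$ by
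\[
\varphi_t(\lambda)=\int_{S^d}(\cosh t-u_1\sinh t)^{-s}\,\mathrm d\sigma(u),
\]
see \cite{Ch,He}. It is continuous in $\lambda$ and bounded by $1$. If $d/2<s\leq d$ and $\lambda=s(d-s)$, then for all $t\geq0$,
\begin{equation}\label{sph}
C_s^{-1}e^{-(d-s)t}\leq\varphi_t(\lambda)\leq C_se^{-(d-s)t},\qquad|\varphi_t(\lambda')|\leq\varphi_t(\lambda)\ \text{ for }\lambda'\geq\lambda .
\end{equation}

\begin{prop}\label{upper}
Inequality \eqref{speed} holds.
\end{prop}

\begin{proof}
We may assume $s_\infty<d$. Fix $s\in(s_\infty,d)$, $\beta>\alpha$ and $T\geq1$. Then $\lambda=s(d-s)<\less$, so the spectral projection $P$ of $\Delta$ onto $[0,\lambda]$ has finite rank. Consider the bounded operator
\[
\mathcal Bh(x)=\int_{B(x,T+2)}h\,\mathrm d\!\vol=c_d\int_0^{T+2}A_th(x)\sinh^dt\,\mathrm dt ,
\]
where the ball is taken in $X$. By \eqref{sph}, $\|\mathcal B(1-P)\|\leq Ce^{sT}$. Let $\chi$ be multiplication by the indicator function of $\{\rho>R\}$. As $P$ has finite rank, $\|P\chi\|\to0$ when $R\to\infty$. We can therefore fix $R$ such that
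\begin{equation}\label{norm}
\|\mathcal B\chi\|\leq C_0e^{sT},
\end{equation}
where $C_0$ does not depend on $T$. We take $C_0$ larger than the volume $\omega$ of a unit ball in $X$.

For $n>n_0$ let $Y_{n_0,n}$ be the set of $v\in S_p$ such that
\[
\rho(\gamma_v(iT))>R+1\ \text{ for }n_0\leq i\leq n,\qquad\rho(\gamma_v(nT))\leq\beta nT .
\]
Each $v$ in the set in \eqref{speed} belongs to $Y_{n_0,n}$ for some $n_0$ and infinitely many $n$. Choose a maximal family $v_1,\ldots,v_N\in Y_{n_0,n}$ for which the points $\gamma_{v_j}(nT)\in X$ are more than $2$ apart. Then $Y_{n_0,n}$ is covered by $N$ caps of radius $Ce^{-nT}$.

The products $\prod_{i=n_0}^nB(\gamma_{v_j}(iT),1)$, $1\leq j\leq N$, are disjoint. Each consists of sequences $(y_{n_0},\ldots,y_n)$ with
\[
|py_{n_0}|\leq n_0T+1,\quad|y_iy_{i+1}|\leq T+2,\quad\rho(y_i)>R,\quad\rho(y_n)\leq\beta nT+1 .
\]
Let $h$ be the indicator function of $\{\rho\leq\beta nT+1\}$. Its norm in $L^2(M)$ is at most $Ce^{d\beta nT/2}$. Comparing volumes, we get
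\[
N\omega^{n-n_0+1}\leq\int_{B(p,n_0T+1)}(\mathcal B\chi)^{n-n_0}h\,\mathrm d\!\vol\leq C(n_0,T)\,\|(\mathcal B\chi)^{n-n_0}h\|_{L^2(M)} .
\]
The second inequality holds because the ball covers a compact part of $M$ with bounded multiplicity. By \eqref{norm},
\[
N\leq C'(n_0,T)\,(C_0/\omega)^n\,e^{(s+d\beta/2)nT}.
\]
Hence $\limsup_nY_{n_0,n}$ has dimension at most $s+d\beta/2+T^{-1}\log(C_0/\omega)$. Take the union over $n_0$, and then let $T\to\infty$, $s\to s_\infty$ and $\beta\to\alpha$.
\end{proof}

For the lower bound we need cores.

\begin{prop}\label{spectral}
If $\less<d^2/4$, there is $a\geq1$ such that for every $k\geq5b$ there is a $k$-core for $\Phi_{s_\infty}$.
\end{prop}

This is proved in the next section. Together with Theorem \ref{w} for $U=M$, it gives $\dim\E_f\geq s_\infty$ for every rate $f$. If $f(t)=o(t)$, the reverse inequality is Proposition \ref{upper} with $\alpha=0$. This proves Theorem \ref{main2}.

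\section{Proof of Proposition \ref{spectral}}

Write $s=s_\infty\in(d/2,d]$ and $\lambda=\less=s(d-s)$. We shall apply Lemma \ref{prune} to the Liouville measure weighted by an approximate eigenfunction.

\begin{lem}\label{weyl}
There are continuous compactly supported functions $\psi_j\geq0$ on $M$, supported in $\{\rho>j\}$, such that $\|\psi_j\|_2=1$ and
\[
\lim_{j\to\infty}\|A_t\psi_j-\varphi_t(\lambda)\psi_j\|_2=0\qquad\text{for every }t\geq0 .
\]
\end{lem}

\begin{proof}
By the decomposition principle \cite{DL}, the bottom of the Dirichlet spectrum of $\{\rho>j\}$ tends to $\lambda$. Taking absolute values of test functions, we find Lipschitz functions $\psi_j\geq0$ of norm one, with compact support in $\{\rho>j\}$, such that $\int|\nabla\psi_j|^2\to\lambda$.

The spectral measures of the $\psi_j$ are probability measures on $[0,\infty)$ whose means tend to $\lambda$. For $\lambda'<\lambda$ the spectral projection onto $[0,\lambda']$ has finite rank, and $\psi_j\to0$ weakly. So the mass of $[0,\lambda']$ tends to zero. Hence the spectral measures converge to the point mass at $\lambda$. The lemma follows since $\varphi_t$ is bounded and continuous.
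\end{proof}

For $T\geq1$ and $0<\theta<1/2$ put
\[
q_j(x)=\iint_{\angle(v,w)\leq2\theta}\psi_j(\gamma_v(T))\,\psi_j(\gamma_w(T))\,\mathrm d\sigma_x(v)\,\mathrm d\sigma_x(w).
\]
This measures the weight of the pairs of segments at $x$ which nearly retrace each other. The next lemma shows that it is small. As in the cogrowth formula for graphs, this is true only because $s>d/2$.

\begin{lem}\label{back}
There is $C_1$, depending only on $d$ and $s$, such that
\[
\limsup_{j\to\infty}\int_Mq_j\,\mathrm d\!\vol\leq C_1\theta^{2s-d}\varphi_T(\lambda)^2 .
\]
\end{lem}

\begin{proof}
The angle $\vartheta$ between two independent uniform directions has a distribution $\tau$ with density at most $C\vartheta^{d-1}$. If $\angle(v,w)=\vartheta$, the distance $r(\vartheta)$ from $\gamma_v(T)$ to $\gamma_w(T)$ in $X$ satisfies
\[
\sinh(r(\vartheta)/2)=\sinh T\,\sin(\vartheta/2).
\]
Change variables by $v\mapsto-g^Tv$, which preserves $L$. We then start at the point $\gamma_v(T)$ in a uniform direction, travel for time $T$, turn uniformly subject to the angle $\vartheta$, and travel for time $T$ again. By rotational symmetry, the final point is uniform on the sphere of radius $r(\vartheta)$ about the starting point. Therefore
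\[
\int_Mq_j\,\mathrm d\!\vol=\int_0^{2\theta}\langle\psi_j,A_{r(\vartheta)}\psi_j\rangle\,\mathrm d\tau(\vartheta)\longrightarrow\int_0^{2\theta}\varphi_{r(\vartheta)}(\lambda)\,\mathrm d\tau(\vartheta),
\]
by Lemma \ref{weyl} and dominated convergence. Since $e^{r(\vartheta)/2}\geq c\,e^T\vartheta$, the estimates \eqref{sph} bound the limit by
\[
Ce^{-2(d-s)T}\int_0^{2\theta}\vartheta^{2s-d-1}\,\mathrm d\vartheta\leq C_1\theta^{2s-d}\varphi_T(\lambda)^2 .\qedhere
\]
\end{proof}

Fix $\theta$ with $128\,C_1\theta^{2s-d}\leq1/8$, and then $a\geq1$ with $e^{-a}\leq\sin(\theta/2)$. These choices depend only on $d$ and $s$. Let $k\geq5b$, and let $T\geq k$ be a number to be fixed at the end. In what follows $j$ is large, depending on $T$, and in particular $j>k+T$. Write
\[
\varphi=\varphi_T(\lambda),\qquad\psi=\psi_j,\qquad q=q_j,\qquad u=A_T\psi .
\]

On $G=T^1M$ consider the involution $\iota v=-g^Tv$, so that $e(v)=\gamma_v(T)$. The measure
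\[
\mathrm dm(v)=\psi(\pi v)\,\psi(e(v))\,\mathrm dL(v)
\]
is $\iota$-invariant. We have $m=\int\nu_x\,\mathrm d\bar m(x)$ with
\[
\mathrm d\bar m=\psi u\,\mathrm d\!\vol,\qquad\mathrm d\nu_x(v)=\frac{\psi(e(v))}{u(x)}\,\mathrm d\sigma_x(v),
\]
where we set $\nu_x=0$ if $u(x)=0$. The total mass of $m$ and of $\bar m$ is $\langle\psi,u\rangle=\varphi+o(1)$ as $j\to\infty$. For $\varepsilon>0$ let
\[
W_0=\{x\in M:\psi(x)\geq\varepsilon,\ u(x)\geq\varphi\psi(x)/2,\ q(x)\leq u(x)^2/64\}.
\]

\begin{lem}\label{good}
If $j$ is large and then $\varepsilon$ is small, we have $\bar m(M\setminus W_0)<\frac14\bar m(M)$.
\end{lem}

\begin{proof}
Where $u<\varphi\psi/2$ we have $\psi u\leq2(u-\varphi\psi)^2/\varphi$. By Lemma \ref{weyl} this set has $\bar m$-measure $o(1)$. Where $u\geq\varphi\psi/2$ and $q>u^2/64$ we have $\psi u\leq2u^2/\varphi\leq128\,q/\varphi$. By Lemma \ref{back} this set has measure at most $\varphi/8+o(1)$. Finally, for fixed $j$, the measure of $\{\psi<\varepsilon\}$ tends to zero with $\varepsilon$.
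\end{proof}

By Lemma \ref{good} and the invariance of $m$,
\[
m\{v:\pi(v)\in W_0,\ e(v)\in W_0\}\geq\bar m(M)-2\bar m(M\setminus W_0)>\tfrac12\bar m(W_0).
\]
So Lemma \ref{prune} applies. Lift the set it gives to $W\subset X$. On $W$ the function $\rho$ is bounded, and $\psi$ is bounded away from $0$ and $\infty$. Also $\rho\geq k$ on every segment of length $T$ starting in $W$.

Let $x\in W$ and $z\in X$. Every cap of radius $\theta$ in $S_x$ has $\nu_x$-measure at most $1/8$, because the square of its measure is at most $q(x)/u(x)^2$. By \eqref{angle}, the vectors with $(z|\gamma_v(T))_x>a$ lie in such a cap. Hence the set
\[
G_{x,z}=\{v\in S_x:\gamma_v(T)\in W,\ (z|\gamma_v(T))_x\leq a\}
\]
has $\nu_x$-measure at least $1/8$. In other words,
\[
\int_{G_{x,z}}\psi(\gamma_v(T))\,\mathrm d\sigma_x(v)\geq\frac{u(x)}8\geq\frac{\varphi\,\psi(x)}{16}.
\]
Lemma \ref{select}, with $\Phi_d$ and $\ell=T$, gives a finite set $C(x,z)\subset W$ satisfying (C1) and (C2), and such that
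\[
\sum_{y\in C(x,z)}\psi(y)e^{-dT}\geq\frac c{16}\,\varphi\,\psi(x).
\]
By \eqref{sph} it follows that
\[
\sum_{y\in C(x,z)}\psi(y)e^{-sT}\geq c'\psi(x),
\]
with $c'>0$ depending only on $d$ and $s$. If $T$ is chosen so that $c'e^{T/k}\geq1$, this gives (C3) for $\Phi_s$. Thus $W$ is a $k$-core, and Proposition \ref{spectral} is proved.

\section{Examples}

We give two applications, and then indicate the limits of the results.

\subsection{Non-conical limit sets}
Let $M$ be hyperbolic. Let $\Lambda$ be the limit set of $\Gamma$ and $\Lambda_c$ its conical limit set, so that $\E=\partial X\setminus\Lambda_c$. Let $\lambda_0$ be the bottom of the spectrum of $M$.

\begin{cor}\label{noncon}
If $\less<d^2/4$, then $\dim(\Lambda\setminus\Lambda_c)\geq s_\infty$. If $M$ has infinite volume, and either $\Lambda=\partial X$ or $\lambda_0=0$, then $\dim(\Lambda\setminus\Lambda_c)=d$.
\end{cor}

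\begin{proof}
Suppose that the ray $\gamma$ from $p$ to $\xi$ satisfies $\rho(\gamma(t))=o(t)$. A point $y_t\in\Gamma p$ nearest to $\gamma(t)$ has $(y_t|\xi)_p\geq t-o(t)$, so $\xi\in\Lambda$. The first assertion now follows from Theorem \ref{main2}.

The case $\Lambda=\partial X$ is Theorem \ref{main1}. If the volume is infinite, then $0$ is not an eigenvalue, since square integrable harmonic functions on a complete manifold are constant. So $\lambda_0=0$ implies $\less=0$ and $s_\infty=d$.
\end{proof}

By the inequalities of Cheeger and Buser, $\lambda_0=0$ exactly when the Cheeger constant vanishes. Corollary \ref{noncon} therefore extends the result of \cite{MY} on surfaces with zero Cheeger constant to all dimensions.

\subsection{Covering spaces}
Condition (BG) holds for every cover of a closed negatively curved manifold, and for every complex hyperbolic manifold. After rescaling the metric, Theorem \ref{main1} shows that $\dim\E=d$ for each of these that has infinite volume. The cover need not be regular.

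Now let $M$ be a regular cover of a hyperbolic manifold, with infinite deck group. Any compactly supported test function can be moved off a given compact set by a deck transformation, so $\less=\lambda_0$. Suppose that the critical exponent $\delta_\Gamma$ exceeds $d/2$. Then $\lambda_0=\delta_\Gamma(d-\delta_\Gamma)$ by \cite{Su}, and Theorem \ref{main2} gives
\[
\dim\E_f=\delta_\Gamma\qquad\text{for every rate }f(t)=o(t).
\]
When $d/2<\delta_\Gamma<d$, the set $\E$ has full measure, while its slowly escaping part has the smaller dimension $\delta_\Gamma$.

\subsection{The threshold}
A cusped hyperbolic manifold of finite volume has $\less=d^2/4$ and $s_\infty=d/2$, but $\E$ is countable. So the strict inequality in Theorem \ref{main2} cannot be dropped. At the threshold we obtain only the bound $\dim\E_f\leq d/2$ for $f(t)=o(t)$. Hyperbolic space itself shows that \eqref{speed} is attained with $\alpha=1$. We do not know whether the second assertion of Theorem \ref{main1} remains true without (BG).

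\begin{thebibliography}{FJLR15}

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer-Verlag, Berlin, 1999.

\bibitem[BJ97]{BJ}
C.~J. Bishop and P.~W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997), 1--39.

\bibitem[Bou95]{Bo}
M.~Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace}, Enseign. Math. \textbf{41} (1995), 63--102.

\bibitem[Cha84]{Ch}
I.~Chavel, \emph{Eigenvalues in Riemannian geometry}, Academic Press, Orlando, 1984.

\bibitem[DL79]{DL}
H.~Donnelly and P.~Li, \emph{Pure point spectrum and negative curvature for noncompact manifolds}, Duke Math. J. \textbf{46} (1979), 497--503.

\bibitem[FJLR15]{FJLR}
A.-H. Fan, T.~Jordan, L.~Liao, and M.~Rams, \emph{Multifractal analysis for expanding interval maps with infinitely many branches}, Trans. Amer. Math. Soc. \textbf{367} (2015), 1847--1870; arXiv:1110.2856.

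\bibitem[FM01]{FM}
J.~L. Fern\'andez and M.~V. Meli\'an, \emph{Escaping geodesics of Riemannian surfaces}, Acta Math. \textbf{187} (2001), 213--236.

\bibitem[G\"on08]{Go}
Z.~G\"onye, \emph{Dimension of escaping geodesics}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5589--5602.

\bibitem[GR09]{GR}
K.~Gelfert and M.~Rams, \emph{The Lyapunov spectrum of some parabolic systems}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 919--940.

\bibitem[Hel84]{He}
S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, Orlando, 1984.

\bibitem[KL20]{KL}
M.~Kapovich and B.~Liu, \emph{Hausdorff dimension of non-conical limit sets}, Trans. Amer. Math. Soc. \textbf{373} (2020), 7207--7224.

\bibitem[MRT19]{MRT}
M.~V. Meli\'an, J.~M. Rodr\'{\i}guez, and E.~Tour\'{\i}s, \emph{Escaping geodesics in Riemannian surfaces with variable negative curvature}, Adv. Math. \textbf{345} (2019), 928--971.

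\bibitem[MY25]{MY}
M.~Mj and W.~Yang, \emph{Hausdorff dimension of non-conical and Myrberg limit sets}, Preprint (2025).

\bibitem[Nic89]{Ni}
P.~J. Nicholls, \emph{The ergodic theory of discrete groups}, London Mathematical Society Lecture Note Series, vol. 143, Cambridge University Press, Cambridge, 1989.

\bibitem[PPS15]{PPS}
F.~Paulin, M.~Pollicott, and B.~Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque \textbf{373} (2015).

\bibitem[RV23]{RV}
F.~Riquelme and A.~Velozo, \emph{On the Hausdorff dimension of geodesics that diverge on average}, Preprint (2023).

\bibitem[Sul87]{Su}
D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\end{thebibliography}
\end{document}
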